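\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\title{Embeddings between Borel linear orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{facts}[theorem]{Facts}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{definitions}[theorem]{Definitions}
\newtheorem*{nota}{Notation}

\newcommand{\inj}{\leq_{i}}
\newcommand{\strong}{\leq_{s}}
\newcommand{\sub}{\subseteq}
\newcommand{\sq}{\sqsubseteq}
\newcommand{\bS}{\mathbf{\Sigma}}
\newcommand{\bP}{\mathbf{\Pi}}
\newcommand{\bD}{\mathbf{\Delta}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
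\newcommand{\cS}{\mathcal{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\U}{\mathsf{U}}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\last}{last}
\DeclareMathOperator{\Pat}{Pat}

\begin{document}
\pagestyle{plain}

\begin{abstract}
We prove in ZFC that embeddability is a better-quasi-order on the class of
all Borel linear orders. This solves a problem of Louveau and Saint-Raymond.
\end{abstract}
\maketitle

\tableofcontents

\section{Some history and the problem}

By Laver's solution (\cite{Laver}) of Fra\"iss\'e's conjecture
(\cite{Fraisse}), embeddability is a well-quasi-order (wqo), and even a
better-quasi-order (bqo), on the $\sigma$-scattered linear orders. It is not a
wqo on the suborders of the real line (\cite{DM}), but the counterexamples are
built from a well-ordering of the continuum. Are the \emph{Borel} linear orders
well-quasi-ordered by embeddability?

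This is the problem of Louveau and Saint-Raymond (\cite{LSR}; see also
\cite[12.1]{Miller}). Every Borel linear order embeds in a lexicographic power
$\mathbb{R}^\alpha$ with $\alpha$ countable. They obtained a positive answer
for $\alpha=2$ in ZFC, for finite $\alpha$ under projective determinacy, and
for $\alpha=\omega$ under hyperprojective determinacy. We show that the answer
is positive for all Borel linear orders, with no hypothesis beyond ZFC.

The parallel question for order preserving surjections was answered for
countable orders by Landraitis (\cite{Landraitis}) and by Camerlo, Carroy and
Marcone (\cite{CCM}). The latter authors also treat complete uncountable orders
under scatteredness assumptions. Our theorem gives the same conclusion for all
complete Borel orders.

The obstacle to a proof in ZFC is that in a Borel sum $\sum_{r\in\mathbb{R}}L_r$
the type of $L_r$ is not a Borel function of $r$. The natural games comparing
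two such sums are therefore not Borel. We attach to each order the set of
\emph{patterns} that it realizes. Patterns form a bqo, and realizing one is an
analytic condition. By reflection, an order which omits finitely many patterns
is dominated by Borel data which omit them too. At that point Borel determinacy
is enough.

Section \ref{background} collects the known results that we use. In Section
\ref{terms} we describe Borel functions into a bqo by well-founded terms.
Section \ref{sieves} proves a definability theorem for these terms, on a
non-separable space and modulo small sets. Section \ref{structure} introduces
patterns and contains the main result, Theorem \ref{main}. Section
\ref{special} gives consequences for analytic suborders, for the number of
equimorphism types, and for epimorphisms.

\section{Background}\label{background}

\subsection{On Borel linear orders}

\begin{definitions}~
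\begin{itemize}
\item A \emph{Borel linear order} is a standard Borel space with a Borel linear
ordering.
\item $K\inj L$ means that there is an order preserving injection of $K$ into
$L$. No definability is required of the injection. Two orders are
\emph{equimorphic} if each embeds in the other.
\item For $\beta<\omega_1$, $B_\beta$ is the lexicographic power
$\mathbb{Q}^{\omega^\beta}$. Thus $B_0=\mathbb{Q}$.
\end{itemize}
\end{definitions}

\begin{theorem}[\cite{HMS}]\label{HMS}
Every Borel linear order has an order preserving Borel injection into
$2^\alpha$, ordered lexicographically, for some $\alpha<\omega_1$.
\end{theorem}

\begin{nota}
Fix an infinite countable ordinal $\alpha$. A \emph{node} is an element of
$N=2^{\leq\alpha}$. We identify $N$ with a closed subset of $\omega^\omega$.
The \emph{cone} of $s$ is $[s]=\{x\in2^\alpha\mid s\sub x\}$. For incomparable
nodes, $s<u$ means that $[s]$ lies to the left of $[u]$; this linearly orders
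every antichain. For $E\sub N$, $E^\downarrow$ is the set of initial segments
of members of $E$, and $E$ is a \emph{tree} if $E=E^\downarrow$.

For a tree $E\sub2^{<\alpha}$ and $s\in2^{<\alpha}$, let $\partial(E,s)$ be the
set of minimal proper extensions of $s$ lying outside $E$. It is an antichain
whose cones partition $[s]$. If $E$ is a chain, $\partial(E,s)$ has order type
$\gamma+\delta^\star$ with $\gamma,\delta\leq\alpha+1$.
\end{nota}

\begin{definition}
Let $Q$ be a countable bqo. A \emph{coloured order} is a pair $a=(K,f)$ with
$K\sub2^\alpha$ analytic and $f:2^\alpha\to Q$ Borel. We write
$(K,f)\inj(L,g)$ if there is an order preserving injection $h:K\to L$ with
$f(x)\leq_Qg(h(x))$ for all $x\in K$. We set $a_s=(K\cap[s],f)$.
\end{definition}

\subsection{On better-quasi-orders}

An \emph{array} in a quasi-order $P$ is a Borel map $\varphi$, with countable
range, from some $[I_0]^\omega$ to $P$. It is \emph{bad} if
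$\varphi(I)\nleq\varphi(I\setminus\{\min I\})$ for all $I$, and $P$ is a bqo if
it has no bad array. Subsets of $P$ are compared by domination: $\cA\leq\cB$ if
each member of $\cA$ is below a member of $\cB$. Ordinal-indexed sequences are
compared by termwise domination along an increasing map of the indices. A
\emph{downset} is a downward closed set.

For (1)--(4) below see \cite{NW,Simpson}.

\begin{facts}\label{bqo}~
\begin{enumerate}
\item The ordinals form a bqo. A bad array in a finite union has a restriction
lying in one of the pieces. A bad array in a finite product has a restriction
with a bad coordinate.
\item If $\varphi$ is a bad array of subsets of $P$, or of sequences from $P$,
there is a bad array $\psi$ in $P$, on a smaller domain, such that $\psi(I)$ is
a member, or an entry, of $\varphi(I)$.
\item Let $\prec$ be a well-founded strict partial order contained in $\leq_P$.
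For each bad array $\varphi$ there is a bad array $\psi\preceq\varphi$ such that
no bad array is $\prec\psi$. Here arrays are compared pointwise, and the smaller
one may have a smaller domain. We call such a $\psi$ \emph{minimal}.
\item A downset of a bqo is the complement of the upward closure of a finite
set. The downsets form a bqo under inclusion, and a countable bqo has countably
many of them.
\item If $P$ is a countable bqo and $\gamma<\omega_1$, the sequences from $P$ of
length at most $\gamma$ fall into countably many equivalence classes, each of
them Borel.
\end{enumerate}
\end{facts}

\begin{proof}[Proof of (5)]
The greedy algorithm compares two such sequences in countably many steps, so the
quasi-order is Borel. Its strict part is well-founded by (2), hence of countable
height by Facts \ref{dst}.3 below. Inequivalent sequences of the same height are
incomparable, so each height carries finitely many classes.
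\end{proof}

\subsection{On definability}

A property of sets is \emph{$\Pi^1_1$ on $\Sigma^1_1$} if, for every
$\Sigma^1_1$ family $(A_r)$, the set of $r$ such that $A_r$ has the property is
$\Pi^1_1$. An operator $\Gamma$ on sets is \emph{$\Sigma^1_1$ on $\Sigma^1_1$}
if $(\Gamma(A_r))$ is a $\Sigma^1_1$ family whenever $(A_r)$ is. We use both
notions in boldface form and in lightface form relative to a real. For the
following facts see \cite{Kechris,Moschovakis,HMS,Gao}.

\begin{facts}\label{dst}~
\begin{enumerate}
\item (Novikov) If an analytic set is covered by coanalytic sets $O_i$,
$i\in\omega$, then it is covered by Borel sets $O'_i\sub O_i$.
\item (Reflection) A $\Sigma^1_1$ set with a property which is $\Pi^1_1$ on
$\Sigma^1_1$ has a $\Delta^1_1$ superset with that property.
\item An analytic well-founded relation has countable height.
\item (Kuratowski) Countably many $\bS^0_\rho$ subsets of a Polish space are open
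in some finer Polish topology consisting of $\bS^0_\rho$ sets.
\item The $\Delta^1_1(p)$ sets can be enumerated as $C_{e,p}$, where $e\in\omega$
and $(e,p)$ ranges over a $\Pi^1_1$ set of \emph{codes}, so that on codes
membership is both $\Sigma^1_1$ and $\Pi^1_1$.
\item (Gandy) Fix a real $z$. Call $x$ \emph{low} if $\omega_1^{z,x}=\omega_1^z$,
and let $\Omega$ be the set of low points. It is $\Sigma^1_1(z)$, and its
intersection with any $\Sigma^1_1(z)$ set is Borel. If $p$ is low, every
non-empty $\Sigma^1_1(z,p)$ set meets $\Omega$.
\item (Martin) A game of length $\omega$ with moves in an arbitrary set is
determined if its payoff is Borel in the product of discrete topologies.
\end{enumerate}
\end{facts}

\begin{lemma}\label{majorant}
Let $\Gamma$ be monotone and $\Sigma^1_1$ on $\Sigma^1_1$. Let $A$ be
$\Sigma^1_1$ with $\Gamma(A)\sub A$, and let $O\supseteq A$ be $\Pi^1_1$. Then
there is a $\Delta^1_1$ set $C$ with $A\sub C\sub O$ and $\Gamma(C)\sub C$.
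\end{lemma}

\begin{proof}
By reflection choose $\Delta^1_1$ supersets $C_n$ of $A$ with $C_0\sub O$ and
$\Gamma(C_{n+1})\sub C_n$. The requirements on the codes are $\Pi^1_1$, so the
sequence can be taken uniformly $\Delta^1_1$. Let $C=\bigcap_nC_n$.
\end{proof}

\section{Borel functions into a bqo}\label{terms}

The Wadge theory of bqo-valued functions goes back to van Engelen, Miller and
Steel (\cite{vEMS}). Our terms are a variant of the nested trees of Kihara and
Montalb\'an (\cite{KM}), interpreted set-theoretically as in
\cite{Selivanov,KS}. Theorem \ref{exact} is a form of the description of Wadge
degrees in \cite{KM}. We prove it directly, in the form we need.

\subsection{Terms: definition and first properties}

\begin{definitions}
Let $P$ be a quasi-order.
\begin{itemize}
\item Each $q\in P$ is a \emph{term} over $P$, of \emph{level}
$\ell(q)=\omega_1$. Suppose that $1\leq\rho<\omega_1$, that $t_0$ is a term of
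level $>\rho$, and that $\cF$ is a countable set of terms of level $\geq\rho$.
Then $\langle\rho,t_0,\cF\rangle$ is a term of level $\rho$. Its
\emph{components} are $t_0$ and the members of $\cF$. The elements of $P$
occurring in a term are its \emph{leaves}.
\item We define $t\sq t'$ recursively. It holds if $t,t'\in P$ and $t\leq_Pt'$;
or if $t\sq t''$ for a component $t''$ of $t'$; or if
$t=\langle\rho,t_0,\cF\rangle$ and $t'=\langle\rho',t'_0,\cF'\rangle$ with
$\rho\leq\rho'$, $t_0\sq t'_0$ and $\cF\sq\cF'$. By induction this is a
quasi-order.
\item Let $W$ and the sets $C_q$ be subsets of a Polish space. For $q\in P$, $W$
is \emph{$q$-covered} by $(C_q)$ if $W\sub C_q$. It is
\emph{$\langle\rho,t_0,\cF\rangle$-covered} if there are countably many
(possibly no) $\bS^0_\rho$ sets $U_i$ and terms $t_i\in\cF$, $i\geq1$, such that
each $W\cap U_i$ is $t_i$-covered and $W\setminus\bigcup_iU_i$ is $t_0$-covered.
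\end{itemize}
\end{definitions}

Covers pass to subsets and pull back under continuous maps. Each point of a
$t$-covered set lies in $C_q$ for some leaf $q$ of $t$. A set contained in $C_q$
for all leaves $q$ is $t$-covered.

\begin{lemma}\label{termlemma}~
\begin{enumerate}
\item Suppose $t\sq t'$, and $C_q\sub C'_{q'}$ whenever $q\leq_Pq'$ are leaves
of $t$ and $t'$ respectively. A set $t$-covered by $(C_q)$ is $t'$-covered by
$(C'_{q'})$.
\item If $\varphi$ is a bad array of terms, there is a bad array $\psi$ in $P$
such that $\psi(I)$ is a leaf of $\varphi(I)$. So the terms over a bqo form a bqo.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Argue by induction on $t'$. When $t$ is below a component of
$t'=\langle\rho',t'_0,\cF'\rangle$, use no set $U_i$ if the component is $t'_0$,
and use the whole space otherwise. In the last clause keep the same sets $U_i$.

(2) Take a minimal bad array below $\varphi$ for the subterm relation. We may
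assume that all of its values are in $P$, or that none is. In the second case the
triples $(\rho,t_0,\cF)$ form a bad array in the product. Facts \ref{bqo}.1 and
\ref{bqo}.2 then give a bad array of components, against minimality.
\end{proof}

\subsection{Exact descriptions}

In this subsection $Y$ is Polish, $P$ is a countable bqo and $c:Y\to P$ is Borel.

\begin{definitions}
Let $W\sub Y$.
\begin{itemize}
\item $c$ is \emph{below} $t$ on $W$ if $W$ is $t$-covered by the sets
$\{y\mid c(y)\leq q\}$.
\item $c$ \emph{reaches} $t$ on $W$ if $W$ is not $t$-covered by the sets
$\{y\mid q\nleq c(y)\}$.
\item $\Phi_\rho(W)$ is the set of terms of level $\geq\rho$ that $c$ reaches on
$W$.
\item $W$ is \emph{$\rho$-exact} if on $W$ the function $c$ is below some member
of $\Phi_\rho(W)$.
\item A $\bS^0_\rho$ set is \emph{$\rho$-tame} if each of its $\bS^0_\rho$
subsets is a countable union of $\rho$-exact $\bS^0_\rho$ sets.
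\end{itemize}
\end{definitions}

The set $\Phi_\rho(W)$ increases with $W$. By Lemma \ref{termlemma} it is a
downset of a bqo, so it can be minimized over any non-empty family of sets $W$.
Being $\rho$-tame is preserved by countable unions and by $\bS^0_\rho$ subsets.
A $\bS^0_\rho$ set is $\rho$-tame as soon as each of its $\bS^0_\rho$ subsets is
$\rho$-tame or $\rho$-exact.

\begin{lemma}\label{onestep}
A $\bS^0_\rho$ set $V$ which is $(\rho+1)$-tame is $\rho$-tame.
\end{lemma}

\begin{proof}
Write tame and exact for $\rho$-tame and $\rho$-exact, and suppose that $V$ is
not tame. Shrinking $V$, assume that $\Phi_\rho(W)=\Phi_\rho(V)$ for every
$\bS^0_\rho$ set $W\sub V$ which is not tame.

Call $(W,U)$ a \emph{pair} if $U\sub W\sub V$ are $\bS^0_\rho$, $U$ is tame and
$W$ is not. Choose a pair $(V_1,U_1)$ for which
$\Phi=\Phi_{\rho+1}(V_1\setminus U_1)$ is minimal. The set $V_1\setminus U_1$ is
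a countable union of $(\rho+1)$-exact $\bS^0_{\rho+1}$ sets. Hence it is a
countable union of $\bP^0_\rho$ sets $F_n$, on each of which $c$ is below a
member of $\Phi$.

Take a Polish topology $\tau\sub\bS^0_\rho$ in which $V_1$ and $U_1$ are open and
the $F_n$ are closed. Let $U^*$ be the union of all tame $\tau$-open subsets of
$V_1$. It is tame and contains $U_1$, so $V_1\setminus U^*$ is a non-empty Polish
subspace covered by the $F_n$. By the Baire category theorem there are $n$ and a
$\tau$-open $V_2\sub V_1$ with $\emptyset\neq V_2\setminus U^*\sub F_n$. In
particular $V_2$ is not tame. Fix $t_0\in\Phi$ such that $c$ is below $t_0$ on
$F_n$.

We reach a contradiction by showing that each $\bS^0_\rho$ set $W\sub V_2$ which
is not tame is exact. The set $W\cap U^*$ is a countable union of exact
$\bS^0_\rho$ sets. Their terms form a countable set $\cF\sub\Phi_\rho(V)$, and $c$
is below $t=\langle\rho,t_0,\cF\rangle$ on $W$. Suppose that $c$ does not reach
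$t$ on $W$, as witnessed by sets $U'_i$ and terms $t_i\in\cF$. Since
$t_i\notin\Phi_\rho(W\cap U'_i)$, each $W\cap U'_i$ is tame. So, setting
$U=W\cap(U^*\cup\bigcup_iU'_i)$, we get a pair $(W,U)$ with
$W\setminus U\sub V_1\setminus U_1$. But $c$ does not reach $t_0$ on
$W\setminus U$, against the minimality of $\Phi$.
\end{proof}

\begin{theorem}\label{exact}
The space $Y$ is a countable union of open sets $V_i$ for which there are terms
$t_i$ such that, on $V_i$, the function $c$ is below $t_i$ and reaches $t_i$.
\end{theorem}

\begin{proof}
If all fibres of $c$ are $\bS^0_\lambda$ then $Y$ is $\lambda$-tame, because a
non-empty subset of $c^{-1}(q)$ is exact with term $q$. So it suffices to prove,
by induction on $\lambda$, that for $\rho\leq\lambda$ every $\lambda$-tame
$\bS^0_\rho$ set $V$ is $\rho$-tame. The successor step is Lemma \ref{onestep}.

Let $\lambda$ be a limit and suppose that $V$ is not $\rho$-tame. Call
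$(W,\sigma)$ \emph{wild} if $\sigma<\lambda$ and $W\sub V$ is $\bS^0_\sigma$ but
not $\sigma$-tame. By the induction hypothesis, $(W,\sigma)$ remains wild when
$\sigma$ is increased below $\lambda$. Choose a wild $(W_0,\sigma_0)$ for which
$\Phi=\Phi_\lambda(W_0)$ is minimal. Since $V$ is $\lambda$-tame,
$W_0=\bigcup_kF_k$, where each $F_k$ has Borel rank less than $\lambda$ and $c$ is
below some $t_k\in\Phi$ on $F_k$.

No wild $(W,\sigma)$ has $W\sub F_k$. Indeed, every $\bS^0_\sigma$ subset of such
a $W$ which is not $\sigma$-tame reaches $t_k$, by minimality, and so is
$\sigma$-exact. This would make $W$ $\sigma$-tame.

Given a wild $(W_k,\sigma_k)$, choose $\sigma_{k+1}\in[\sigma_k,\lambda)$ with
$F_k\in\bD^0_{\sigma_{k+1}}$. Then $(W_k\setminus F_k,\sigma_{k+1})$ is wild. Take
a Polish topology $\tau_k\sub\bS^0_{\sigma_{k+1}}$, finer than that of $Y$, in
which $W_k\setminus F_k$ is open, and a complete metric $d_k$ for it. Write
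$W_k\setminus F_k$ as a countable union of $\bS^0_{\sigma_{k+1}}$ sets whose
$\tau_k$-closures stay inside it and whose $d_j$-diameters are at most $2^{-k}$
for all $j\leq k$. One of these sets is wild; call it $W_{k+1}$.

Points $y_k\in W_k$ converge in every $\tau_j$, necessarily to one and the same
limit. This limit lies in $W_0$ and in no $F_k$, a contradiction.
\end{proof}

\section{Sieves}\label{sieves}

\subsection{Small sets of nodes}

\begin{nota}
Let $X$ be the space of strictly increasing $\omega$-sequences of nodes. Let $R$
be a Borel subset of $\omega^\omega$, whose elements are \emph{parameters}, and
let $Z=R\times X$. For $x=(r,x_0,x_1,\dots)\in Z$ put $\lim x=\bigcup_nx_n$ and
$x|n=(r,x_0,\dots,x_{n-1})$. Increasing tuples of this last form are
\emph{positions} of length $n$. If $p$ is a position, $\last p$ is its last entry
and $Z_p$ is the set of points extending $p$. When $R$ is a singleton we drop the
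parameter and write $X$ for $Z$.

A \emph{cylinder} is a set $\{x\mid x|n\in W\}$ with $W$ Borel. Let $\bS_1(Z)$ be
the class of countable unions of cylinders, and generate $\bS_\rho(Z)$ and
$\bP_\rho(Z)$ from it in the usual way. In $Z$, covers always refer to this
hierarchy.
\end{nota}

\begin{definitions}
An analytic set of nodes is \emph{$0$-small} if it is a chain. For
$1\leq\beta<\omega_1$ we proceed by recursion.
\begin{itemize}
\item A \emph{$\beta$-sieve} on $Z$ is a sequence $(\gamma_k,E^k)_{k\in\omega}$,
where $\gamma_k<\beta$ and $E^k$ is a Borel family of $\gamma_k$-small trees
$E^k_p$ indexed by the positions. It \emph{traps} $x$ if, for some $k$ and $n$, all
the nodes $x_m$ belong to $E^k_{x|n}$.
\item An analytic $E\sub N$ is \emph{$\beta$-small} if some $\beta$-sieve on $X$
traps every $x$ with $\lim x\in E^\downarrow$.
\item Let $t$ be a term, and let $A_q\sub Z$ for each leaf $q$ of $t$. The family
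$(A_q)$ \emph{$\beta$-misses} $t$ if, for some $\beta$-sieve, the set of untrapped
points is $t$-covered by the sets $Z\setminus A_q$. Otherwise it
\emph{$\beta$-meets} $t$.
\end{itemize}
\end{definitions}

Countably many $\beta$-sieves can be merged into one. Analytic subsets of small
sets are small, and $E$ is $\beta$-small exactly when $E^\downarrow$ is. For
$\beta\geq1$, $E$ is $\beta$-small exactly when the single set
$\{x\mid\lim x\in E^\downarrow\}$ $\beta$-misses a term consisting of one leaf.

\begin{prop}\label{definable}
Let $\beta\geq1$, let $t$ be a term and let the sets $A_q\sub Z$ be analytic.
\begin{enumerate}
\item The set of $r\in R$ such that the sections $(A_q)_r\sub X$ $\beta$-meet $t$
is analytic.
\item If this set is empty, then $(A_q)$ $\beta$-misses $t$.
\item Being $\beta$-small is $\Pi^1_1$ on $\Sigma^1_1$ in the boldface sense. An
analytic set of nodes which is not $\beta$-small contains an antichain of order
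type $B_\beta$.
\end{enumerate}
\end{prop}

Parts (1) and (2) are in the line of Louveau's separation theorem
(\cite{Lou80}) and its extensions (\cite{LSR87,KS}), and the closure operators
below are adapted from \cite{Lou80}. Part (3), together with Lemma \ref{frontier},
is a form of Louveau's dichotomy for Borel orders (\cite{Lou89}).

By reflection, (3) implies that every $\beta$-small set $E$ is contained in a
Borel $\beta$-small tree: take a Borel small $C\supseteq E^\downarrow$, and keep
the nodes all of whose initial segments are in $C$.

\subsection{The effective analysis}\label{effective}

We prove Proposition \ref{definable} by induction on $\beta$. Fix $\beta$, $t$ and
$(A_q)$. Fix also a real $z$ relative to which the following hold: $\alpha$,
$\beta$, the term $t$ and the levels occurring in it are recursive; $R$ and $N$
are $\Delta^1_1$; the $A_q$ are uniformly $\Sigma^1_1$; and being $\gamma$-small
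is $\Pi^1_1$ on $\Sigma^1_1$, uniformly in $\gamma<\beta$. The last requirement
can be met by applying the induction hypothesis to a universal set (for
$\gamma=0$ it is clear). All lightface notions in this subsection are relative
to $z$, and $\rho,\sigma$ range over non-zero ordinals recursive in $z$.

\begin{definitions}~
\begin{itemize}
\item $G$ is the set of $x\in Z$ such that, for all $n$ and all $\gamma<\beta$, no
$\gamma$-small tree in $\Delta^1_1(x|n)$ contains all the nodes $x_m$.
\item A \emph{$\rho$-neighbourhood} of $x$ is a set $C\in\Delta^1_1(x|n)$, for some
$n$, such that $x\in C\sub Z_{x|n}$ and either $C=Z_{x|n}$ or $C$ is
$\sigma$-closed for some $\sigma<\rho$. The set $\cl_\rho A$ consists of the points
all of whose $\rho$-neighbourhoods meet $A$. The set $A$ is \emph{$\rho$-closed} if
$\cl_\rho A\sub A$.
\item For the subterms of $t$ we put $H_q=A_q\cap G$ and
\[
H_{\langle\rho,t_0,\cF\rangle}=H_{t_0}\cap\bigcap_{t'\in\cF}\cl_\rho H_{t'}.
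\]
\end{itemize}
\end{definitions}

Each $Z_p$ is $\rho$-closed. A $\rho$-neighbourhood is a $\rho$-neighbourhood of
each of its points, and remains one when intersected with a set $Z_p$ containing
the point. So $\cl_\rho$ is monotone and idempotent, and it is \emph{local}:
$Z_p\cap\cl_\rho A=\cl_\rho(Z_p\cap A)$.

By Facts \ref{dst}.5 the set $G$ is $\Sigma^1_1$. If $\cl_\sigma$ is $\Sigma^1_1$
on $\Sigma^1_1$, then being $\sigma$-closed is a $\Pi^1_1$ property of codes. By
effective transfinite recursion, $\cl_\rho$ is therefore $\Sigma^1_1$ on
$\Sigma^1_1$, and all the sets $H_{t'}$ are $\Sigma^1_1$.

\begin{lemma}\label{backforth}
Let $A,B\sub Z_p$ be $\Sigma^1_1(p)$ and let $\sigma<\rho$. If $B$ meets
$\cl_\rho A$, then $A$ meets $\cl_\sigma B$.
\end{lemma}

\begin{proof}
Otherwise Lemma \ref{majorant} gives a $\sigma$-closed $C\in\Delta^1_1(p)$ with
$\cl_\sigma B\sub C\sub Z_p\setminus A$. This is a $\rho$-neighbourhood of every
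point of $B$, and it is disjoint from $A$.
\end{proof}

\begin{lemma}\label{separation}
Let $A,B\sub Z$ be arbitrary analytic sets.
\begin{enumerate}
\item If $B\cap\cl_\rho A=\emptyset$, some set in $\bS_\rho(Z)$ contains $B$ and is
disjoint from $A$.
\item If $B\cap G=\emptyset$, some $\beta$-sieve traps every point of $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Argue by induction on $\rho$. Consider the triples $i=(n,e,\xi)$ with
$0\leq\xi<\rho$. Let $W_i$ be the coanalytic set of positions $p$ of length $n$
such that $(e,p)$ is a code, $C_{e,p}\sub Z_p\setminus A$, and $C_{e,p}$ is
$\xi$-closed (for $\xi=0$: equal to $Z_p$). The coanalytic sets
\[
O_i=\{x\mid x|n\in W_i\text{ and }x\in C_{e,x|n}\}
\]
cover $B$, so some Borel sets $O'_i\sub O_i$ cover $B$. The analytic set
$\{x|n\mid x\in O'_i\}$ is contained in a Borel set $W'_i\sub W_i$.

The sets $C_i=\bigcup_{p\in W'_i}C_{e,p}$ are Borel, cover $B$, and are disjoint
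from $A$. If $\xi=0$ then $C_i$ is a cylinder. Otherwise $C_i$ is $\xi$-closed by
locality. The induction hypothesis, applied to $C_i$ and its complement, then gives
$C_i\in\bP_\xi(Z)$. So $\bigcup_iC_i\in\bS_\rho(Z)$.

(2) For $i=(n,e,\gamma)$ with $\gamma<\beta$, let $W_i$ be the set of $p$ of length
$n$ such that $(e,p)$ codes a $\gamma$-small tree. Let $O_i$ be the set of $x$ such
that $x|n\in W_i$ and all $x_m$ lie in the corresponding tree. Obtain $W'_i$ as in
(1). Let $E^i_p$ be the tree coded by $(e,p)$ if $p\in W'_i$, and the empty tree
otherwise.
\end{proof}

\begin{lemma}\label{certificate}
If $H_t=\emptyset$ then $(A_q)$ $\beta$-misses $t$.
\end{lemma}

\begin{proof}
We show by induction on the subterms $t'$ of $t$ that, if $B$ is analytic and
disjoint from $H_{t'}$, then for some sieve the untrapped part of $B$ is
$t'$-covered by the sets $Z\setminus A_q$. For a leaf $q$, apply Lemma
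\ref{separation}.2 to $B\cap A_q$.

Let $t'=\langle\rho,t_0,\cF\rangle$, and list $\cF$ as $(t_i)_{i\geq1}$. The set
$B\cap H_{t_0}$ is covered by the coanalytic sets $Z\setminus\cl_\rho H_{t_i}$,
hence by Borel subsets of them. By Lemma \ref{separation}.1 it is covered by sets
$U_i\in\bS_\rho(Z)$ with $U_i\cap H_{t_i}=\emptyset$. Apply the induction
hypothesis to $B\cap U_i$ and $t_i$, and to $B\setminus\bigcup_iU_i$ and $t_0$.
Then merge the sieves.
\end{proof}

For the next two lemmas there is no parameter, so $Z=X$.

\begin{lemma}\label{branching}
Let $A\sub G\cap X_p$ be non-empty and $\Sigma^1_1(p)$, and let $\gamma<\beta$.
Then the tree $T(A)=\{x_m\mid x\in A,\ m\in\omega\}^\downarrow$ is not
$\gamma$-small. Moreover there are positions $p_i$, $i\in B_\gamma$, properly
extending $p$, such that $A$ meets each $X_{p_i}$, and $\last p_i<\last p_j$
whenever $i<j$.
\end{lemma}

\begin{proof}
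If $T(A)$ were $\gamma$-small, reflection would put it inside a $\gamma$-small tree
in $\Delta^1_1(p)$, contradicting $A\sub G$.

For the second claim it suffices to find an antichain of type $B_\gamma$ in $T(A)$,
and then to follow points of $A$ past its nodes. For $\gamma\geq1$ use the
induction hypothesis. For $\gamma=0$, apply the first claim to the sets
$A\cap X_{x|n}$ with $x\in A$. It shows that every node of $T(A)$ has two
incomparable extensions in $T(A)$. So $T(A)$ contains a copy of the binary tree,
and hence an antichain of type $\mathbb{Q}$.
\end{proof}

\begin{definitions}
Suppose $H_t\neq\emptyset$, and let $G'=\bigcup_qH_q$.
\begin{itemize}
\item A \emph{condition at $p$} is a non-empty $\Sigma^1_1(p)$ subset of
$G'\cap X_p$.
\item A \emph{test tree} is a rooted tree $M$ of height $\omega$ with a position
$p_w$ attached to each $w\in M$, as follows. The root carries the empty position.
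Each $w$ has one child $w'$ for each condition $A$ at $p_w$. The position $p_{w'}$
properly extends $p_w$, and $A\cap\Omega$ meets $X_{p_{w'}}$.
\end{itemize}
A test tree is countable, so its space of branches $[M]$ is Polish. Let
$\pi:[M]\to X$ send a branch to the union of its positions.
\end{definitions}

All positions of a test tree are low. So, by Facts \ref{dst}.6, $A\cap\Omega$ is a
condition at $p_w$ whenever $A$ is.

\begin{lemma}\label{test}
If $H_t\neq\emptyset$ and $M$ is a test tree, then $[M]$ is not $t$-covered by the
sets $[M]\setminus\pi^{-1}(A_q\cap\Omega)$.
\end{lemma}

\begin{proof}
For a condition $A$ at $p_w$, let $[w,A]$ be the set of branches $v$ through $w$
with $\pi(v)\in A$. These sets are the basis of a topology on $Y=\pi^{-1}(G')$
which refines the usual one. Below, category refers to this topology, and Borel
classes refer to the usual topology of $[M]$.

The basic sets are non-empty and $Y$ is a Baire space, by the standard argument for
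the Gandy--Harrington topology. Namely, choose $w_0\subsetneq w_1\subsetneq\cdots$
and conditions $A_0\supseteq A_1\supseteq\cdots$ at the $p_{w_n}$, entering the
given dense open sets, if any, one at a time. Write each $A_k$ as the projection of
a $\Pi^0_1(p_{w_k})$ set. At step $n$ shrink the current condition so as to fix one
more digit of a witness for each $A_k$, $k\leq n$, and then pass to a child. The
branch $v$ through the $w_n$ satisfies $\pi(v)\in\bigcap_kA_k$. Notice also that
$Y\cap\pi^{-1}(\Omega)$ is open and dense.

\smallskip
\emph{Claim 1.} Let $U\sub[M]$ be $\bS^0_\rho$ and let $A$ be a condition at $p_w$.
If $U$ is meager in $[w,A]$, it is meager in $[w,G'\cap\cl_\rho A]$.

We prove the contrapositive by induction on $\rho$. If $\rho=1$, then $U$ contains
all the branches through some $w'\supseteq w$ such that $X_{p_{w'}}$ meets
$\cl_1A$. Then $X_{p_{w'}}$ meets $A$, and $U\supseteq[w',A\cap X_{p_{w'}}]$.

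If $\rho>1$, some $\bP^0_\sigma$ set $F\sub U$ with $\sigma<\rho$ is comeager in a
basic set $[w',B]$, where $w'\supseteq w$ and $B\sub\cl_\rho A$. By the induction
hypothesis for its complement, $F$ is comeager in $[w',G'\cap\cl_\sigma B]$. By
locality and Lemma \ref{backforth}, $A\cap\cl_\sigma B$ is a condition at $p_{w'}$.
So $F$ is comeager in $[w',A\cap\cl_\sigma B]\sub[w,A]$.

\smallskip
\emph{Claim 2.} Let $t'$ be a subterm of $t$. Let $W\sub[M]$ be $\bS^0_{\ell(t')}$
(Borel, if $t'$ is a leaf) and $t'$-covered by the sets in the statement. Then $W$
is meager in the open set $\pi^{-1}(H_{t'})$.

For a leaf $q$, the set $W\cap\pi^{-1}(H_q)$ is disjoint from $\pi^{-1}(\Omega)$.
Let $t'=\langle\rho,t_0,\cF\rangle$, and let the cover be given by sets $U_i$ and
terms $t_i$. Since $\ell(t_0)>\rho$, the induction hypothesis applies to
$W\setminus\bigcup_iU_i$, which is thus meager in $\pi^{-1}(H_{t_0})$. Since
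$\ell(t_i)\geq\rho$, it applies to $W\cap U_i$, which is thus meager in
$\pi^{-1}(H_{t_i})$. By Claim 1 at the root, $W\cap U_i$ is meager in
$\pi^{-1}(G'\cap\cl_\rho H_{t_i})$. Both $H_{t_0}$ and $G'\cap\cl_\rho H_{t_i}$
contain $H_{t'}$, so the claim follows.

\smallskip
As $\pi^{-1}(H_t)$ is open and non-empty, Claim 2 rules out a $t$-cover of $[M]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{definable}]
We first show that, without parameter, $(A_q)$ $\beta$-meets $t$ if and only if
$H_t\neq\emptyset$. One implication is Lemma \ref{certificate}. For the other,
assume $H_t\neq\emptyset$ and let $(\gamma_k,E^k)$ be a $\beta$-sieve. List all pairs
of integers as $(k_n,j_n)$, with $j_n\leq n$.

Build a test tree as follows. Let $w$ have height $n$ and let $A$ be a condition at
$p_w$. By Lemma \ref{branching}, $T(A\cap\Omega)$ is not contained in the tree
$E^{k_n}_{p_w|j_n}$. So we can choose the position of the child with its last node
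outside that tree. Then no $\pi(v)$ is trapped. Preimages of cylinders under $\pi$
are clopen, so a $t$-cover of the untrapped points by the sets $X\setminus A_q$ would
pull back to a cover forbidden by Lemma \ref{test}.

Now allow parameters. Every position includes its parameter. Hence the section of
$H_t$ at $r$ is the set $H_t$ of the family of sections at $r$, computed from the
real $(z,r)$. So the set in (1) is the projection of $H_t$, which is analytic. Part
(2) follows from Lemma \ref{certificate}.

The first claim of (3) is a special case of (1). For the second, suppose that $E$ is
not $\beta$-small, and choose $z$ for the set $\{x\mid\lim x\in E^\downarrow\}$. By
Lemma \ref{certificate}, $H=\{x\in G\mid\lim x\in E^\downarrow\}$ is non-empty. Write
$H$ as the projection of a $\Pi^0_1$ set. Write also
$\omega^\beta=\sum_n\omega^{\gamma_n}$ with $\gamma_n<\beta$, so that $B_\beta$ is the
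lexicographic product of the $B_{\gamma_n}$.

Apply Lemma \ref{branching} repeatedly. At step $n$ apply it, with $\gamma=\gamma_n$,
to the set of points of $H$ that extend the current position and have a witness
extending the digits fixed so far. Then fix one more digit for each of the new
positions. Every element of $B_\beta$ determines in this way a point $x\in H$. The
limits of these points form an antichain of type $B_\beta$, and each of them has an
extension in $E$.
\end{proof}

\subsection{Cutting a tree along a sieve}

\begin{definition}\label{decomposition}
Let $P\sub2^{<\alpha}$ be a Borel tree, let $R\sub P$ be Borel, and let
$(\gamma_k,E^k)$ be a $\beta$-sieve on $Z=R\times X$. Fix a list $(k_n,j_n)$ as above.
The \emph{decomposition} $\T$ is the following Borel set of positions. It contains all
positions of length $0$. For $p\in\T$ of length $n$, put
\[
F(p)=\partial\big(P\cap E^{k_n}_{p|j_n},\ \last p\big).
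\]
The children of $p$ in $\T$ are the positions $p^\frown u$ with $u\in F(p)\cap P$. The
nodes in $F(p)\setminus P$ are the \emph{exits} of $p$. We write $[\T]\sub Z$ for the
set of infinite branches.
\end{definition}

By construction no point of $[\T]$ is trapped. For $p\in\T$, the cone $[\last p]$ is
partitioned into the cones of the exits of the positions $p'\supseteq p$ and the cones
$[\lim x]$ for $x\in[\T]\cap Z_p$. Two different pieces lie above different members of
some $F(p')$, and are ordered as those members are.

\begin{lemma}\label{frontier}
If $E\sub2^{<\alpha}$ is a Borel $\beta$-small tree, then $\partial(E,s)\inj B_\beta$.
Hence in Definition \ref{decomposition} we have $F(p)\inj B_{\gamma_{k_n}}$.
\end{lemma}

\begin{proof}
Argue by induction on $\beta$. If $\beta=0$ or $s\notin E$, the set $\partial(E,s)$ is
countable. Otherwise form $\T$ from $P=E$, $R=\{s\}$ and a sieve witnessing that $E$ is
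small. No branch has its limit in $E$, so $\partial(E,s)$ consists of the exits and of
the limits of branches.

Each $F(p)$ embeds in $B_{\gamma_{k_n}}$ by the induction hypothesis. Code an element of
$\partial(E,s)$ by concatenating the images of the nodes on its path. The code has
length at most $\omega^\beta$, and padding with zeros gives the embedding.
\end{proof}

\section{The structure of $\inj$ on Borel orders}\label{structure}

Fix a countable bqo $Q$.

\subsection{Patterns}

The patterns $\U_\beta$ below play the part of the universal orders in Laver's proof.

\begin{definitions}
\emph{Patterns} are generated by the following rules.
\begin{itemize}
\item Each $q\in Q$ is a pattern.
\item If $\bar S$ and $\bar T$ are sequences of patterns, of countable ordinal length
and possibly empty, then the \emph{comb} $\mathsf{C}(\bar S,\bar T)$ is a pattern. Its
\emph{components} are the entries of $\bar S$ and $\bar T$.
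\item If $1\leq\beta<\omega_1$, $\cA$ is a countable set of patterns, and $t$ is a term
whose leaves are subsets of $\cA$, then $\U_\beta(\cA,t)$ is a pattern. Its
\emph{components} are the members of $\cA$.
\end{itemize}
We define $S\sq S'$ recursively. It holds if $S$ is $\sq$ a component of $S'$, and also
in the following three \emph{direct} cases:
\begin{itemize}
\item $q\sq q'$ if $q\leq_Qq'$;
\item $\mathsf{C}(\bar S,\bar T)\sq\mathsf{C}(\bar S',\bar T')$ if $\bar S\sq\bar S'$ and
$\bar T\sq\bar T'$;
\item $\U_\beta(\cA,t)\sq\U_{\beta'}(\cA',t')$ if $\cA\sq\cA'$ and either $\beta<\beta'$,
or $\beta=\beta'$ and $t\sq t'$. Here leaves are compared by domination.
\end{itemize}
\end{definitions}

\begin{lemma}\label{patternbqo}
The patterns form a bqo under $\sq$.
\end{lemma}

\begin{proof}
Reflexivity and transitivity follow by induction on the rightmost pattern. Suppose that
there is a bad array, and take a minimal one for the relation of being an iterated
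component. We may assume that its values are all of the same kind. They cannot be in $Q$.
If they are combs, Facts \ref{bqo}.1 and \ref{bqo}.2 give a bad array of components.
Otherwise the triples $(\beta,\cA,t)$ form a bad array in the product, so after restriction
the sets $\cA$ or the terms $t$ form a bad array. By Lemma \ref{termlemma}.2 and Facts
\ref{bqo}.2, we again get a bad array of components. This contradicts minimality.
\end{proof}

\begin{definition}\label{support}
Let $a=(K,f)$ be a coloured order, and let $V$ assign a set of patterns $V(u)$ to each node
$u$. We say that $V$ \emph{supports} $S$ at $s$ in the following cases.
\begin{itemize}
\item $S=q$, and $q\leq_Qf(x)$ for some $x\in K\cap[s]$.
\item $S=\mathsf{C}((S_i)_{i<\gamma},(T_j)_{j<\delta})$, and there is an antichain
\[
u_0<u_1<\cdots\ <\ \cdots<v_1<v_0
\]
of type $\gamma+\delta^\star$, consisting of extensions of $s$, with $S_i\in V(u_i)$ and
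$T_j\in V(v_j)$.
\item $S=\U_\beta(\cA,t)$, and $t$ is $\beta$-met by the family of sets
\[
A_\cB=\{x\in X\mid s\subsetneq\lim x,\ \forall n\ \cA\sub V(x_n),\ \cB\sub V(\lim x)\},
\]
where $\cB$ ranges over the leaves of $t$.
\end{itemize}
Only the components of $S$ matter here. So there is a unique assignment $\Pat_a$ such that
$S\in\Pat_a(s)$ if and only if $\Pat_a$ supports $S$ at $s$. In that case $s$
\emph{realizes} $S$ in $a$.
\end{definition}

\begin{lemma}\label{realization}
For each $S$, the nodes realizing $S$ form an analytic tree. Each $\Pat_a(s)$ is a downset.
\end{lemma}

\begin{proof}
Analyticity follows by induction on $S$ from Proposition \ref{definable}.1, with $s$ as
parameter. Closure under initial segments is clear.

Let $s$ realize $S'$ and let $S\sq S'$. We argue by induction on $S'$. The node $s$ realizes
every component of $S'$; for a pattern $\U_\beta$ this is because some $A_\cB$ is non-empty.
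The direct cases for colours and combs are immediate.

Let $S=\U_\beta(\cA,t)$ and $S'=\U_{\beta'}(\cA',t')$, with families $(A_\cB)$ and
$(A'_{\cB'})$. If $\beta=\beta'$, the induction hypothesis gives $A'_{\cB'}\sub A_\cB$
whenever $\cB\sq\cB'$, and Lemma \ref{termlemma}.1 applies.

Suppose $\beta<\beta'$, and let $E$ be the set of extensions of $s$ realizing all of $\cA'$.
It is not $\beta$-small. Otherwise a Borel $\beta$-small tree containing $E$ would give a
$\beta'$-sieve trapping every point of every $A'_{\cB'}$. Given a $\beta$-sieve, add to it the
chain $\{s\}^\downarrow$. Some untrapped $x$ has $\lim x\in E^\downarrow$. Then
$s\subsetneq\lim x$, and $\lim x$ realizes all of $\cA$ by the induction hypothesis. So $x$
lies in every $A_\cB$, and $(A_\cB)$ $\beta$-meets $t$.
\end{proof}

\subsection{Building embeddings}

Fix two coloured orders $a=(K,f)$ and $b$.

\begin{definition}
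A pattern $S$ \emph{bounds} a node $s$ if $a_s\inj b_{s'}$ for every node $s'$ that realizes
$S$ in $b$.
\end{definition}

If $S$ bounds $s$ and $S\sq S'$, then $S'$ bounds $s$.

\begin{lemma}\label{easybounds}
Let $F$ be an antichain whose cones partition $[s]$, and suppose that $S_u$ bounds $u$ for each
$u\in F$.
\begin{enumerate}
\item If $F$ has type $\gamma+\delta^\star$ with $\gamma,\delta<\omega_1$, then the corresponding
comb of the $S_u$ bounds $s$.
\item If $\beta\geq1$, $F\inj B_\beta$, and all the $S_u$ lie in a countable set $\cA$, then
$\U_\beta(\cA,\cA)$ bounds $s$. Here the term is the single leaf $\cA$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s'$ realize the pattern in $b$. It suffices to map $F$ increasingly onto an antichain of
extensions of $s'$, so that the image of $u$ realizes $S_u$. In (1) this is the definition. In
(2), the set of extensions of $s'$ realizing all of $\cA$ is not $\beta$-small, so it contains an
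antichain of type $B_\beta$ by Proposition \ref{definable}.3.
\end{proof}

The next lemma is the only place where determinacy is used. Its game is of the same kind as
Davis's perfect set game (\cite{Davis}).

\begin{lemma}\label{game}
Let $\T$ be the decomposition given by $P$, $R$ and a $\beta$-sieve. Let $p\in\T$, and let
$\U_\beta(\cA,t)$ be a pattern. Assume that:
\begin{enumerate}
\item each exit of a position extending $p$ is bounded by a member of $\cA$;
\item $[\T]\cap Z_p$ is $t$-covered by Borel sets $D_\cB\sub[\T]$ such that, for $x\in D_\cB$, some
member of $\cB$ bounds $\lim x$.
\end{enumerate}
Then $\U_\beta(\cA,t)$ bounds $\last p$.
\end{lemma}

\begin{proof}
Let $s'$ realize $\U_\beta(\cA,t)$ in $b$, and let $A_\cB\sub X$ be the sets of Definition
\ref{support} for $\Pat_b$ and $s'$. Choose $z$ for this family as in Subsection \ref{effective}.
By Lemma \ref{certificate}, $H_t\neq\emptyset$.

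Consider the following game. A state is a pair $(p',y')$, where $p'\in\T$ and $y'$ is a position
without parameter. The initial state is $(p,\emptyset)$. At the state $(p',y')$:
\begin{itemize}
\item II assigns to each $u\in F(p')$ a position $y_u$ properly extending $y'$. The nodes
$\last y_u$ must extend $s'$ and realize all of $\cA$ in $b$, and $u<u'$ must imply
$\last y_u<\last y_{u'}$.
\item I then picks $u\in F(p')\cap P$, and the new state is $(p'^\frown u,y_u)$.
\end{itemize}
A player who cannot move loses. An infinite run produces $x\in[\T]$ and $y\in X$. Player II wins it
if $x\in D_\cB$ and $y\in A_\cB\cap\Omega$ for some leaf $\cB$. By Facts \ref{dst}.6 and
\ref{dst}.7 the game is determined.

Suppose that I has a winning strategy. We build a test tree $M$, attaching to each $w\in M$ a
partial run that follows the strategy and ends in a state $(p',p_w)$. Let $A$ be a condition at
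$p_w$. By Lemma \ref{frontier}, $F(p')\inj B_\gamma$ for some $\gamma<\beta$. Lemma
\ref{branching}, applied to $A\cap\Omega$, gives positions $y_u$ for $u\in F(p')$, correctly
ordered, such that $A\cap\Omega$ meets each $X_{y_u}$. Lengthen them along points of $A\cap\Omega$
until their last nodes extend $s'$. Since $A\sub\bigcup_\cB A_\cB$, this is possible and yields a
legal move for II. The answer of I defines the child of $w$ for $A$.

Each branch $v$ of $M$ gives a run won by I, with outcome $(\theta(v),\pi(v))$. Hence
\[
\theta^{-1}(D_\cB)\sub[M]\setminus\pi^{-1}(A_\cB\cap\Omega)
\]
for every leaf $\cB$. Preimages of cylinders under $\theta$ are clopen. So the cover in (2) pulls
back to a cover of $[M]$ which contradicts Lemma \ref{test}.

Thus II has a winning strategy. It assigns to each exit $u$ beyond $p$ the node $\last y_u$, and to
each branch $x$ through $p$ the node $\lim y$. In both cases the assigned node realizes a pattern
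which bounds the given piece of $[\last p]$. By the rules, the assigned nodes extend $s'$ and form an
antichain ordered as the pieces are. The union of the embeddings of the pieces shows that
$a_{\last p}\inj b_{s'}$.
\end{proof}

\subsection{Finding a bound}

\begin{prop}\label{bound}
For every countable set $\cS$ of patterns, there is a pattern $S$ which bounds the empty node and
such that every $T\in\cS$ with $T\sq S$ belongs to $\Pat_a(\emptyset)$.
\end{prop}

\begin{proof}
Enlarge $\cS$ so that it contains $Q$ and is closed under components. The \emph{trace} of a pattern
$S$ is $\tr S=\{T\in\cS\mid T\sq S\}$.

\smallskip
\emph{Step 1: a Borel majorant.} View subsets $V$ of $N\times\cS$ as assignments. Let $\Gamma(V)$ be
the set of $(s,T)\in N\times\cS$ such that $V$ supports $T$ at $s$, or $T\sq T'\in V(s')$ for some
$T'$ and some $s'\supseteq s$. The operator $\Gamma$ is monotone. It is $\Sigma^1_1$ on $\Sigma^1_1$,
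in the boldface sense, by Proposition \ref{definable}.1. By Lemma \ref{realization}, the restriction
of $\Pat_a$ to $\cS$ is analytic and closed under $\Gamma$. So Lemma \ref{majorant} gives a Borel
$J\sub N\times\cS$ containing this restriction, with
\[
\Gamma(J)\sub J\qquad\text{and}\qquad J(\emptyset)=\Pat_a(\emptyset)\cap\cS.
\]
Each $J(s)$ is a downset of $\cS$, and $J(s')\sub J(s)$ when $s\sub s'$.

Say that $S$ \emph{fits} $s$ if $S$ bounds $s$ and $\tr S\sub J(s)$. A Borel set of nodes is
\emph{good} if there is a Borel map on it, with countable range, which assigns to each node a pattern
that fits it. Good sets are closed under countable unions and Borel subsets. We show that $N$ is good,
which proves the proposition.

The set $2^\alpha$ is good. Assign to $x$ the pattern $f(x)$ if $f(x)\in J(x)$. Otherwise
$x\notin K$, and we assign the empty comb, which every assignment supports. By Facts \ref{bqo}.4 it
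remains to show, by induction on the downsets $D$ of $\cS$, that
\[
R=\{s\in2^{<\alpha}\mid J(s)=D\}
\]
is good.

\smallskip
\emph{Step 2: the obstructions.} Let $P=\{s\in2^{<\alpha}\mid J(s)\supseteq D\}$, a Borel tree. Every
extension $u$ of a node of $R$ has $J(u)\sub D$. By the induction hypothesis there is a Borel map
$u\mapsto S_u$ with countable range, defined when $u\in2^\alpha$ or $J(u)\subsetneq D$, such that $S_u$
fits $u$. Let $\cA$ be the set of its values whose trace is contained in $D$.

Let $\cM$ be the set of patterns of the form $\U_\gamma(\cA',t')$ in $\cS\setminus D$ with
$\cA'\sub D$. We shall use the following observation.
\begin{itemize}
\item[$(*)$] Let $S$ be a pattern $\U_\gamma(\cdot,\cdot)$ whose components have their traces in $D$.
If $\tr S\not\sub D$, then some member of $\cM$ is directly below $S$.
\end{itemize}
To see this, take $T\in\tr S\setminus D$ of least rank. Its components are in $D$, and it is not below
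a component of $S$.

If $\cM=\emptyset$, then $\U_\alpha(\cA,\cA)$ fits every $s\in R$. This follows from $(*)$ and from
Lemma \ref{easybounds}.2 with $F=[s]$, as $2^\alpha\inj B_\alpha$. So assume $\cM\neq\emptyset$. Let
$\beta$ be the least index of a member of $\cM$, and let $\cM_\beta$ be the set of members with that
index.

Let $\U_\beta(\cA',t')\in\cM_\beta$. Since $\Gamma(J)\sub J$, this pattern is not supported by $J$ at any
$r\in R$. Apply Proposition \ref{definable}.2, with $r$ as parameter, to each member of $\cM_\beta$.
Merge the resulting $\beta$-sieves on $Z=R\times X$, and let $\T$ be the decomposition given by $P$, $R$
and the merged sieve.

All the nodes of a branch $x\in[\T]$ have $J$-value $D\supseteq\cA'$, and $x$ is not trapped. Therefore:
\begin{itemize}
\item[$(**)$] For each $\U_\beta(\cA',t')\in\cM_\beta$, the set $[\T]$ is $t'$-covered by the sets
$C_\cB=\{x\mid\cB\not\sub J(\lim x)\}$.
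\end{itemize}
The leaves $\cB$ of $t'$ are subsets of $D$. So $J(\lim x)\subsetneq D$ for all $x\in[\T]$, and
$c(x)=S_{\lim x}$ defines a Borel map $c:[\T]\to\cA$. Likewise $S_u$ is defined, and lies in $\cA$, for
every exit $u$.

Call a Borel subset of $\T$ good if there is a Borel map on it, with countable range, which assigns to
$p$ a pattern fitting $\last p$. We show that $\T$ is good. Its positions of length $0$ then witness
that $R$ is good.

\smallskip
\emph{Step 3: the settled positions.} Fix the covers in $(**)$; they involve countably many cylinders.
Give each level of $\T$ a Polish topology with the same Borel sets, so that the restriction maps between
levels are continuous and the bases of these cylinders are clopen. Then $[\T]$, as the inverse limit of
the levels, is Polish. The covers in $(**)$ are covers for this topology. Conversely, its $\bS^0_\rho$
sets are traces of sets in $\bS_\rho(Z)$.

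Apply Theorem \ref{exact} to the map $x\mapsto\{c(x)\}$, obtaining open sets $V_i$ and terms $t_i$ whose
leaves are singletons. Each $V_i$ is a countable union of cylinders. So there are Borel sets
$\T_i\sub\T$, closed under extension in $\T$, such that every branch through a member of $\T_i$ lies in
$V_i$ and every branch passes through some $\T_i$. Call the positions in $\bigcup_i\T_i$ \emph{settled}.

We claim that $S=\U_\beta(\cA,t_i)$ fits $\last p$ for every $p\in\T_i$. It bounds $\last p$ by Lemma
\ref{game}, applied with $D_{\{T\}}=\{x\in[\T]\mid c(x)\sq T\}$. Suppose that $\tr S\not\sub D$. By $(*)$
and the minimality of $\beta$, there is $\U_\beta(\cA',t')\in\cM_\beta$ with $t'\sq t_i$. If $\cB$ is a
leaf of $t'$ with $\cB\sq\{T\}$, and if $T\sq c(x)$, then $\cB\sub\tr c(x)\sub J(\lim x)$. In other words,
\[
[\T]\cap C_\cB\sub\{x\mid T\not\sq c(x)\}\qquad\text{whenever }\cB\sq\{T\}.
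\]
By $(**)$ and Lemma \ref{termlemma}.1, $V_i$ is $t_i$-covered by the sets $\{x\mid T\not\sq c(x)\}$. But
$x\mapsto\{c(x)\}$ reaches $t_i$ on $V_i$, a contradiction. So the set of settled positions is good.

\smallskip
\emph{Step 4: the unsettled positions.} These form a well-founded Borel forest, whose height is countable
by Facts \ref{dst}.3. The positions of rank at most $\nu$ in this forest form a coanalytic set. We prove
by induction on $\nu$ that every Borel set $W$ of such positions is good.

The children of the members of $W$ form a Borel set. Each child is settled or has rank less than $\nu$. By
Step 3, Facts \ref{dst}.1 and the induction hypothesis, this set of children is good. Adding the exits, we
get a countable set $\cC$ and a Borel choice of patterns $S_{p,u}\in\cC$ fitting $u$, for $p\in W$ and
$u\in F(p)$. We may assume that all members of $\cC$ have their traces in $D$.

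Suppose $\beta>1$. By Lemma \ref{frontier}, $F(p)\inj B_\gamma$ for some $\gamma$ with $1\leq\gamma<\beta$
which depends only on the length of $p$. Then $\U_\gamma(\cC,\cC)$ bounds $\last p$ by Lemma
\ref{easybounds}.2. Its trace is contained in $D$, by $(*)$ and the minimality of $\beta$.

Suppose $\beta=1$. Then $F(p)$ is of the form $\partial(E,\last p)$ for a chain $E$. Let $S_p$ be the comb
of the $S_{p,u}$; it bounds $\last p$ by Lemma \ref{easybounds}.1. Let $T\in\tr S_p$. If $T$ is below a
component of $S_p$, then $T\in D$. Otherwise $T$ is a comb directly below $S_p$. Then a subset of $F(p)$
shows that $J$ supports $T$ at $\last p$, so again $T\in D$. Thus $S_p$ fits $\last p$.

The two sequences forming $S_p$ have length at most $\alpha+1$ and depend on $p$ in a Borel way. By Facts
\ref{bqo}.5 we can replace them by fixed representatives of their equivalence classes. This gives a Borel
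map with countable range, and completes the proof.
\end{proof}

\subsection{The bqo $\inj$ on Borel orders}

\begin{theorem}\label{comparison}
Let $a$ and $b$ be coloured orders. If $\Pat_a(\emptyset)\sub\Pat_b(\emptyset)$, then $a\inj b$.
\end{theorem}

\begin{proof}
By Lemmas \ref{patternbqo} and \ref{realization}, there are finitely many patterns $T_1,\dots,T_k$ such
that $\Pat_b(\emptyset)$ consists of the patterns above none of them. No $T_i$ belongs to
$\Pat_a(\emptyset)$. By Proposition \ref{bound}, some pattern $S$ bounds the empty node and is above no
$T_i$. So the empty node realizes $S$ in $b$, and $a\inj b$.
\end{proof}

This yields the main result, in the coloured form that corresponds to the preservation of bqos in
\cite{LSR}.

\begin{theorem}[ZFC]\label{main}
The class of Borel linear orders is a bqo under embeddability.

More generally, let $Q$ be any bqo. Consider the pairs $(K,f)$, where $K$ is an analytic suborder of a
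Borel linear order and $f$ is a Borel map with countable range from that Borel order to $Q$. These pairs
form a bqo under the order preserving injections $h$ satisfying $f(x)\leq_Qg(h(x))$, where $g$ is the
colouring of the target.
\end{theorem}

\begin{proof}
An array takes countably many values. By Theorem \ref{HMS} we may therefore assume that they are all
coloured orders for a single $\alpha$ and a single countable $Q$. By Theorem \ref{comparison}, the map
$a\mapsto\Pat_a(\emptyset)$ turns a bad array of coloured orders into a bad array of downsets of patterns.
There is no such array, by Lemma \ref{patternbqo} and Facts \ref{bqo}.4.
\end{proof}

\section{Consequences for some classes of orders}\label{special}

In this section $Q$ has a single element $q$, so that coloured orders are just analytic subsets of
$2^\alpha$.

\subsection{Equimorphism types}

\begin{cor}
Every analytic suborder $K$ of a Borel linear order is equimorphic to a Borel linear order.
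\end{cor}

\begin{proof}
Assume $K\sub2^\alpha$. Choose $T_1,\dots,T_k$ whose upward closure is the complement of
$\Pat_K(\emptyset)$. Take $\cS$ containing them, and $J$, as in Step 1 of Proposition \ref{bound}. The set
$L=\{x\in2^\alpha\mid q\in J(x)\}$ is Borel and contains $K$. By induction on patterns,
$\Pat_L(s)\cap\cS\sub J(s)$ for all $s$. So no $T_i$ belongs to $\Pat_L(\emptyset)$, and $L\inj K$ by
Theorem \ref{comparison}.
\end{proof}

\begin{cor}
Up to equimorphism there are exactly $\aleph_1$ Borel linear orders.
\end{cor}

\begin{proof}
The countable ordinals give $\aleph_1$ types. Conversely, fix $\nu<\omega_1$, and consider the patterns in
which all ranks, lengths, levels and indices are at most $\nu$. By Facts \ref{bqo}.4 and \ref{bqo}.5, and
induction on the ranks of terms and patterns, they fall into countably many equivalence classes. So there
are at most $\aleph_1$ classes of patterns, and by Facts \ref{bqo}.4 at most $\aleph_1$ downsets. For each
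of the $\aleph_1$ values of $\alpha$, Theorem \ref{comparison} shows that the downset $\Pat_K(\emptyset)$
determines $K$ up to equimorphism.
\end{proof}

\subsection{Epimorphisms between complete orders}

For non-empty orders, write $K\strong L$ if $L$ maps onto $K$ by an order preserving surjection. An order
is \emph{complete} if every non-empty subset which is bounded above has a supremum. We use \cite[Lemma
15]{CCM}: for complete $K$, we have $K\strong L$ if and only if there is an embedding of $K$ into $L$ which
is cofinal in case $K$ has no maximum, and coinitial in case $K$ has no minimum.

\begin{cor}
The relation $\strong$ is a bqo on the non-empty complete Borel linear orders.
\end{cor}

\begin{proof}
Split the class into four parts according to which endpoints exist; it suffices to treat each part. For
orders with both endpoints, $\strong$ coincides with $\inj$, and Theorem \ref{main} applies.

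Let $K$ have no endpoints. By Theorem \ref{HMS} it contains no copy of $\omega_1$ or $\omega_1^\star$. So
there is an increasing sequence $(k_n)_{n\in\mathbb{Z}}$ which is unbounded in both directions. Associate
with $K$ the two sequences of Borel orders
\[
\big([k_n,k_{n+1}[\big)_{n\in\omega}\qquad\text{and}\qquad\big([k_{-n-1},k_{-n}[\big)_{n\in\omega}.
\]
If both sequences of $K$ are below the corresponding sequences of $L$, the embeddings of the intervals
combine into a cofinal and coinitial embedding. Then $K\strong L$. These pairs of sequences form a bqo by
Theorem \ref{main} and Facts \ref{bqo}.

For orders with exactly one endpoint, replace the sequence on that side by a single interval.
\end{proof}

\end{document}
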